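\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Law}{\mathrm{Law}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eqdf}{\stackrel{\mathrm{def}}{=}}

\begin{document}

\title[Spectral gaps for two random permutations]{Uniform spectral gaps for two random permutations in large representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

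\begin{abstract}
Let $a,b$ be independent uniformly random elements of the symmetric group $S_n$, and fix $\eta>0$. We prove that with probability tending to $1$ as $n\to\infty$, the pair $a,b$ has a spectral gap, bounded below in terms of $\eta$ only, in every irreducible representation of dimension at least $(n!)^\eta$. This is deduced from the fact that all sets of size at most $(n!)^{1-\eta}$ expand uniformly in the associated $4$-regular Cayley graph.

As an application, for any closed orientable hyperbolic surface $X$ there is $\lambda=\lambda(X,\eta)>0$ such that with probability tending to $1$, a random $S_n$-cover of $X$ has at most $(n!)^\eta$ Laplace eigenvalues in $[0,\lambda]$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our subject is expansion in the Cayley graph of the symmetric group with respect to two random generators. We first discuss the graph, and then turn to random covers of surfaces.

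Let $a,b\in S_n$. The \emph{Cayley graph} of $(a,b)$ has vertex set $S_n$ and joins each $x$ to $xa^{\pm1}$ and $xb^{\pm1}$. Its normalized adjacency operator is the image in the right regular representation of
\[
T\eqdf\tfrac14\left(a+a^{-1}+b+b^{-1}\right).
\]
The spectrum of the graph is therefore made up of the spectra of the matrices $\pi(T)$, where $\pi$ runs over the irreducible unitary representations of $S_n$ and is counted $\dim\pi$ times.

Now choose $a,b$ independently and uniformly. An event holds \emph{asymptotically almost surely} (a.a.s.) if its probability tends to $1$ as $n\to\infty$. By Dixon's theorem \cite{Dixon}, $a$ and $b$ a.a.s. generate $A_n$ or $S_n$. It is a long-standing problem whether $\|\pi(T)\|$ is a.a.s. bounded away from $1$, uniformly in $n$ and in $\pi$ with $\dim\pi>1$; see \cite{HSZ,PP} and \cite[\S6.2]{vH}. Uniform bounds have been obtained for small representations, up to dimension $\exp(n^\kappa)$ with $\kappa<\frac1{20}$ \cite{Cassidy}. However, nearly all eigenvalues of the Cayley graph come from representations of dimension $(n!)^{1/2-o(1)}$. Our first theorem settles the problem at this end of the range.

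\begin{thm}\label{thm:gap}
There is an absolute constant $c>0$ such that for any $\eta\in(0,\frac12)$, a.a.s.
\[
\|\pi(T)\|\le 1-c\eta^7
\]
for every irreducible unitary representation $\pi$ of $S_n$ with $\dim\pi\ge(n!)^\eta$.
\end{thm}

\begin{rem}
Since $S_n$ has at most $2^n$ irreducible representations, Theorem \ref{thm:gap} controls all but $(n!)^{2\eta+o(1)}$ of the $n!$ eigenvalues of the Cayley graph. The number of generators is the least possible. The result for any larger fixed number of generators follows from the triangle inequality.
\end{rem}

\begin{rem}
We do \emph{not} prove that the Cayley graphs are expanders. Representations whose dimension lies between the range of \cite{Cassidy} and $(n!)^{o(1)}$ are covered by neither result.
\end{rem}

Theorem \ref{thm:gap} comes from an isoperimetric inequality. For $Y\subset S_n$ let
\[
\partial_{a,b}Y\eqdf\{\,x\in Y\,:\,xt\notin Y\text{ for some }t\in\{a^{\pm1},b^{\pm1}\}\,\}.
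\]

\begin{thm}\label{thm:sets}
There is an absolute constant $c>0$ such that for any $\eta\in(0,1)$, a.a.s.
\[
|\partial_{a,b}Y|\ge c\eta^3|Y|\qquad\text{for every }Y\subset S_n\text{ with }|Y|\le(n!)^{1-\eta}.
\]
\end{thm}

\begin{rem}
The girth of the Cayley graph is a.a.s. at least of order $n^{1/3}$ \cite{Eberhard}, which gives such an inequality for sets of size up to $\exp(c'n^{1/3})$.
\end{rem}

We now come to surfaces. Let $X=\Pi\backslash\mathbb H$ be a closed connected orientable hyperbolic surface, and let $\psi$ be a uniformly random element of $\Hom(\Pi,S_n)$. It defines the random degree $n$ cover $X_n\to X$ studied in \cite{MNP,MPvH}. It also defines a cover of degree $n!$,
\[
\widehat X_n\eqdf\Pi\backslash(\mathbb H\times S_n),\qquad w\cdot(z,x)=(wz,\psi(w)x),
\]
which is the Galois closure of $X_n\to X$ when $\psi$ is onto.

\begin{thm}\label{thm:surfaces}
There is $c_X>0$ such that for any $\eta\in(0,1)$, a.a.s. the Laplacian of $\widehat X_n$ has at most $(n!)^\eta$ eigenvalues in $[0,c_X\eta^7]$, counted with multiplicity.
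\end{thm}

\subsection{Prior work}

\textbf{Cayley graphs of symmetric groups.} Kassabov \cite{Kassabov} constructed generating sets of bounded size that make the symmetric groups into expanders. For two random generators, Helfgott, Seress and Zuk \cite{HSZ} proved a spectral gap of order at least $n^{-3}(\log n)^{-O(1)}$. Their bound applies to all nontrivial representations of the generated group, but it decays with $n$.

\textbf{Small representations.} Friedman, Joux, Roichman, Stern and Tillich \cite{FJRST} proved a uniform gap for the action on $r$-tuples with $r$ fixed. Strong convergence, and with it the optimal gap, is due to Bordenave and Collins \cite{BC} for $r\le2$, to Chen, Garza-Vargas, Tropp and van Handel \cite{CGTV} for fixed $r$, and to Cassidy \cite{Cassidy} for $r\le n^\kappa$ with $\kappa<\frac1{20}$. Cassidy's theorem is the closest earlier result to ours, and it is the one deep input to our proof.

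\textbf{The Bourgain--Gamburd method.} Random pairs give expanders in $\mathrm{SL}_2(\mathbf F_p)$ \cite{BG}, and more generally in finite simple groups of Lie type of bounded rank \cite{BGGT}. In these works a product theorem shows that the random walk spreads over $|G|^{1-\eta}$ elements in $O(\log|G|)$ steps. The multiplicity argument of Sarnak and Xue \cite{SX} then gives the gap. Theorem \ref{thm:sets} provides the first of these steps for $S_n$ without any product theorem; see \eqref{eq:flat}. We use the second step as it stands, and this is the reason that $\dim\pi$ must be large in Theorem \ref{thm:gap}.

\subsection{Overview of proofs and paper organization}

\textbf{Theorems \ref{thm:gap} and \ref{thm:sets}.} We compare the pair $(a,b)$ with several pairs $(a,bz_i)$, $1\le i\le m$, where $z_i$ is a power of one cycle of $a$. This is a discrete version of the twist deformations of Goldman \cite{Goldman}. If $(a,b)$ has a small non-expanding set $Y_0$ with probability bounded below, then one can choose the $z_i$ so that each $(a,bz_i)$ has such a set $Y_i$ too. The product $Y=Y_0\times\cdots\times Y_m$ is then a non-expanding set for the diagonal action of the free group on $S_n^{m+1}$. Our main estimate, Proposition \ref{prop:main}, says that this forces $|Y|>(n!)^{m-4}$. For large $m$ this is a contradiction.

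To prove the main estimate, in \S\ref{sec:walk} we run a stationary random walk $(x_0,\ldots,x_m)$ inside $Y$ and follow the ratios $x_ix_0^{-1}$. All the pairs share the two elements $a$ and $bab^{-1}$, and steps by these leave the ratios unchanged. A step by the second generator multiplies the $i$th ratio by a conjugate of $z_i^{\pm1}$. Thus the ratios behave like the lamp configurations of a permutational wreath product (cf. \cite{BE}). We take steps of the second kind rarely, and in between we use the shared elements, through Cassidy's theorem, to randomize the next conjugate. Confining the walk to $Y$ costs little relative entropy. So after $O(n\log n)$ steps the ratios have entropy close to $m\log n!$, provided that their total increments have few cycles.

This proviso is checked in \S\ref{sec:cycles}. Two points matter there: the entropy cost of confinement is small at \emph{every} step, and the supports of the $z_i$ have size a power of $n$. The proof of the main estimate is completed in \S\ref{sec:entropy}, and Theorems \ref{thm:gap} and \ref{thm:sets} are deduced in \S\ref{sec:proofs}.

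\textbf{Theorem \ref{thm:surfaces}.} This is proved in \S\ref{sec:surfaces}. The images under $\psi$ of the two generators of one handle are nearly independent and uniform, so Theorem \ref{thm:gap} applies to them. We pass to the Laplacian in the manner of Brooks \cite{Brooks} and Burger \cite{Burger}.

\subsection{Notation}

Throughout, $N\eqdf n!$ and logarithms are natural. The group $S_n$ acts on the left on $[n]=\{1,\ldots,n\}$. We write $[n]_r$ for the set of $r$-tuples of distinct points and $(n)_r$ for its size. The number of cycles of $x\in S_n$, including fixed points, is $\cyc(x)$.

\section{Preliminaries}

\subsection{Mixing on tuples}

Let $\Gamma$ be the free group on $\alpha,\beta$, with identity $e$, and put $\gamma\eqdf\beta\alpha\beta^{-1}$. Let $\mu$ be the probability measure on $\Gamma$ with
\[
\mu(e)=\tfrac12,\qquad \mu(\alpha)=\mu(\alpha^{-1})=\mu(\gamma)=\mu(\gamma^{-1})=\tfrac18 .
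\]
A pair $(a,b)$ gives a homomorphism $\phi:\Gamma\to S_n$ with $\phi(\alpha)=a$ and $\phi(\beta)=b$. We use the following strong convergence theorem from \cite[\S1.2]{Cassidy}.

\begin{thm}[Cassidy]\label{thm:cassidy}
Let $\rho_{n,r}$ be the representation of $S_n$ on the orthogonal complement of the invariant vectors in $(\mathbf C^n)^{\otimes r}$, and let $\lambda_\Gamma$ be the regular representation of $\Gamma$. Fix $\kappa<\frac1{20}$, $w\in\mathbf C[\Gamma]$ and $\epsilon>0$. If $(a,b)$ is uniformly random, then a.a.s.
\[
\sup_{1\le r\le n^\kappa}\big|\,\|\rho_{n,r}(\phi(w))\|-\|\lambda_\Gamma(w)\|\,\big|<\epsilon .
\]
\end{thm}

\begin{defn}
The pair $(a,b)$ is \emph{mixing} if for all $1\le r\le n^{1/25}$, all $\omega,y\in[n]_r$ and all $h\ge1$,
\begin{equation}\label{eq:mixing}
\left|\,\mu^{\otimes h}\{(t_1,\ldots,t_h):\phi(t_1\cdots t_h)\omega=y\}-\frac1{(n)_r}\right|\le e^{-h/20}.
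\end{equation}
\end{defn}

\begin{lem}\label{lem:mixing}
A uniformly random pair is a.a.s. mixing.
\end{lem}

\begin{proof}
The elements $\alpha,\gamma$ freely generate a subgroup of $\Gamma$. So by Kesten's theorem \cite{Kesten}, $\|\lambda_\Gamma(\mu)\|=\frac12+\frac{\sqrt3}4<e^{-1/20}$. The functions on $[n]_r$ with sum zero form a subrepresentation of $\rho_{n,r}$. By Theorem \ref{thm:cassidy}, a.a.s. $\phi(\mu)$ has norm at most $e^{-1/20}$ on these functions for all $r\le n^{1/25}$. This implies \eqref{eq:mixing}.
\end{proof}

\subsection{Cycles and twists}

\begin{lem}\label{lem:cycles}
Fix $m\ge1$. For uniformly random $a\in S_n$, a.a.s. there is an integer $s\in[n^{1/100},n^{1/50}]$ such that $a$ has at least $m$ cycles with lengths in $[s,2s)$.
\end{lem}

\begin{proof}
Arratia and Tavar\'e \cite{AT} proved that if $u=o(n)$, the numbers of cycles of lengths $j=1,\ldots,u$ are jointly within $o(1)$ in total variation of independent Poisson variables with means $1/j$. For these Poisson variables, and $s$ running over the powers of $2$ in $[n^{1/100},n^{1/50}]$, the totals over $[s,2s)$ are independent Poisson variables with means in $[\frac12,1]$. Each is at least $m$ with probability bounded below in terms of $m$, and their number tends to infinity.
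\end{proof}

\begin{defn}\label{def:twists}
A \emph{system of $m$ twists} for $a$ is a tuple $z_1,\ldots,z_m\in S_n$ such that, for some integer $s\in[n^{1/100},n^{1/50}]$,
\begin{itemize}
\item each $z_i$ commutes with $a$,
\item the supports $\Omega_i$ of the $z_i$ are pairwise disjoint and $s\le|\Omega_i|<2s$,
\item every cycle of $z_i$ in $\Omega_i$ has length at least $m$.
\end{itemize}
\end{defn}

\subsection{Relative entropy}

For probability measures $P,Q$ on a finite set, let $D(P\|Q)=\sum_xP(x)\log\frac{P(x)}{Q(x)}$. We use the following standard facts: $D$ obeys the chain rule, it is convex in $P$, and it does not increase when $P$ and $Q$ are pushed forward by the same map. If $Q'\le cQ$ pointwise, then
\begin{equation}\label{eq:change}
D(P\|Q)\le D(P\|Q')+\log c .
\end{equation}
Pushing forward by the indicator of an event $\mathcal E$ gives
\begin{equation}\label{eq:event}
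P(\mathcal E)\log\frac1{Q(\mathcal E)}\le D(P\|Q)+\log2 .
\end{equation}

\section{A random walk on a product of non-expanding sets}\label{sec:walk}

\subsection{Statement of the main estimate}

The following statement is deterministic.

\begin{prop}\label{prop:main}
There is an absolute constant $c_0>0$ such that the following holds for $m\ge6$ and $n\ge n_0(m)$. Let $(a,b)$ be mixing, let $z_1,\ldots,z_m$ be a system of $m$ twists for $a$, and let $z_0=1$. If $Y_0,\ldots,Y_m$ are nonempty subsets of $S_n$ with
\[
|\partial_{a,bz_i}Y_i|\le c_0m^{-3}|Y_i|\qquad(0\le i\le m),
\]
then $|Y_0|\cdots|Y_m|>N^{m-4}$.
\end{prop}

The proof occupies \S\S\ref{sec:walk}--\ref{sec:entropy}, where we keep these hypotheses and the notation $s,\Omega_i$ of Definition \ref{def:twists}. The constant $c_0$ is chosen at the very end. Until then, $n$ is assumed large in terms of $m$ and $c_0$, and $C_1,C_2$ denote absolute constants that do not depend on $c_0$. In these sections all probabilities refer to the random walk defined below. We set
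\[
\delta\eqdf20c_0m^{-2},\qquad \ell\eqdf\lceil40ms\log n\rceil,\qquad K\eqdf\lceil mn/s\rceil .
\]

\subsection{Definition of the walk}

Define $\phi_i:\Gamma\to S_n$ by $\phi_i(\alpha)=a$ and $\phi_i(\beta)=bz_i$, so that $\phi_0=\phi$. Since $z_i$ commutes with $a$,
\begin{equation}\label{eq:shared}
\phi_i(\alpha)=a,\qquad\phi_i(\gamma)=bab^{-1}\qquad\text{for all }i.
\end{equation}
The group $\Gamma$ acts on the right on $S_n^{m+1}$ by $x\cdot t=(x_i\phi_i(t))_{0\le i\le m}$. Let
\[
Y\eqdf Y_0\times\cdots\times Y_m,\qquad
B\eqdf\{\,x\in Y\,:\,x\cdot t\notin Y\text{ for some }t\in\{\alpha^{\pm1},\beta^{\pm1},\gamma^{\pm1}\}\,\}.
\]
Each of $\alpha^{\pm1},\beta^{\pm1}$ moves at most $(m+1)c_0m^{-3}|Y|$ points out of $Y$. Each of $\gamma^{\pm1}$ is a product of three of these bijections, and so moves at most three times that number of points out of $Y$. Hence
\begin{equation}\label{eq:boundary}
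|B|\le10(m+1)c_0m^{-3}|Y|\le\delta|Y| .
\end{equation}

Start from a uniformly random point $x(0)\in Y$, and let $\sigma_1,\ldots,\sigma_K\in\{\pm1\}$ be independent uniform signs. The walk $x(u)$ consists of $K$ \emph{rounds}. Round $j$ is made of $\ell$ shuffle steps followed by one twist step, defined as follows when the current state is $x$.
\begin{itemize}
\item \emph{Shuffle step.} Draw $t$ from $\mu$, independently of everything else. If $x\cdot t\in Y$, move there and record the letter $t$. Otherwise stay at $x$ and record the letter $e$.
\item \emph{Twist step.} If $x\cdot\beta^{\sigma_j}\in Y$, move there and record $\epsilon_j=1$. Otherwise stay at $x$ and record $\epsilon_j=0$.
\end{itemize}
After averaging over $t$ or $\sigma_j$, both steps have symmetric transition matrices. So $x(u)$ is uniform on $Y$ at every time $u$, and by \eqref{eq:boundary}
\begin{equation}\label{eq:stationary}
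\Prob(x(u)\in B)\le\delta,\qquad\Prob(\epsilon_j=0)\le\delta .
\end{equation}
Let $\F_u$ be the $\sigma$-algebra generated by $x(0)$, all the signs $\sigma_1,\ldots,\sigma_K$, and the records of the first $u$ steps.

\begin{lem}\label{lem:cost}
Suppose that steps $u+1,\ldots,u+h$ are shuffle steps, with recorded letters $t_1,\ldots,t_h$. Then
\[
\E\,D\big(\Law(t_1,\ldots,t_h\mid\F_u)\,\big\|\,\mu^{\otimes h}\big)\le h\delta .
\]
\end{lem}

\begin{proof}
Given the past, the letter recorded at the state $x$ has a law $\mu_x$ that depends only on $x$. If $x\notin B$ then $\mu_x=\mu$. In all cases $\mu_x\le2\mu$, because $\mu(e)=\frac12$. Hence $D(\mu_x\|\mu)\le\one_B(x)$. The lemma follows from the chain rule and \eqref{eq:stationary}.
\end{proof}

\subsection{The ratios of the coordinates}

If $x$ is the state just before the $j$th twist step, put
\[
p_j\eqdf x_0\,b^{(1+\sigma_j)/2},\qquad\tau_{ij}\eqdf p_jz_i^{\sigma_j}p_j^{-1},\qquad
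L_i\eqdf\tau_{i1}^{\epsilon_1}\tau_{i2}^{\epsilon_2}\cdots\tau_{iK}^{\epsilon_K}\qquad(1\le i\le m).
\]
The permutation $\tau_{ij}$ has support $p_j(\Omega_i)$. It is determined by $\sigma_j$ and the restriction of $p_j$ to $\Omega_i$. If the last $h\le\ell$ shuffle steps of round $j$ are the steps $u+1,\ldots,u+h$, with recorded letters $t_1,\ldots,t_h$, then
\begin{equation}\label{eq:pj}
p_j=x_0(u)\,\phi(t_1\cdots t_h)\,b^{(1+\sigma_j)/2},
\end{equation}
and the two outer factors are $\F_u$-measurable.

\begin{lem}\label{lem:ratio}
Conditionally on $\F_0$, the tuple $L\eqdf(L_1,\ldots,L_m)$ takes at most $|Y|$ values.
\end{lem}

\begin{proof}
By \eqref{eq:shared}, shuffle steps do not change $x_ix_0^{-1}$. A twist step with $\epsilon_j=1$ replaces $x_ix_0^{-1}$ by $x_ibz_ib^{-1}x_0^{-1}$ if $\sigma_j=1$, and by $x_iz_i^{-1}x_0^{-1}$ if $\sigma_j=-1$. In both cases the result is $x_ix_0^{-1}\tau_{ij}$. So the final value of $x_ix_0^{-1}$ is $x_i(0)x_0(0)^{-1}L_i$. Thus $L$ is determined by $x(0)$ and the final state, which lies in $Y$.
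\end{proof}

\section{The expected number of cycles}\label{sec:cycles}

The aim of this section is the following estimate.

\begin{prop}\label{prop:cycles}
For $1\le i\le m$ we have $\E\,\cyc(L_i)\le\left(\frac2m+C_2m\delta\right)n$.
\end{prop}

Fix $i$, and abbreviate $\Omega=\Omega_i$ and $\tau_j=\tau_{ij}$. For $0\le j\le K$ let
\[
\Lambda_j\eqdf\tau_1^{\epsilon_1}\cdots\tau_j^{\epsilon_j},\qquad
V_j\eqdf[n]\setminus\bigcup_{k\le j,\ \epsilon_k=1}p_k(\Omega).
\]
Thus $\Lambda_K=L_i$, and $V_j$ is the set of points untouched after $j$ rounds. Let $Z_j$ be the number of $y'\in p_j(\Omega)$ such that $y'=\Lambda_{j-1}^k(y)$ for some $y\in p_j(\Omega)\setminus\{y'\}$ and some $1\le k<m$.

\subsection{A deterministic bound}

\begin{lem}\label{lem:count}
We have $\cyc(\Lambda_K)\le\frac nm+|V_K|+\sum_{j=1}^KZ_j$.
\end{lem}

\begin{proof}
At most $n/m$ cycles have length $m$ or more, and every point of $V_K$ is fixed by $\Lambda_K$. Let $O$ be any other cycle, so that $|O|<m$ and $O\cap V_K=\emptyset$. Let $j$ be the largest index such that $\epsilon_j=1$ and $O$ meets $S\eqdf p_j(\Omega)$. The later factors of $\Lambda_K$ fix $O$ pointwise, so $O$ is a cycle of $\Lambda_j=\Lambda_{j-1}\tau_j$.

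For $y\in O\cap S$ let $y^+=\Lambda_j^k(y)$ be the first return of $y$ to $S$, so $1\le k<m$. Since $\tau_j$ is the identity off $S$,
\[
y^+=\Lambda_{j-1}^k(\tau_j(y)).
\]
If $y^+=\tau_j(y)$ held for all $y\in O\cap S$, then $O\cap S$ would contain a cycle of $\tau_j$. This is impossible, since such a cycle has length at least $m$. So $y^+\ne\tau_j(y)$ for some $y$, and then $y^+$ is a point of $O$ counted by $Z_j$. Distinct cycles $O$ are disjoint and so give distinct points.
\end{proof}

\subsection{The effect of one round}

Let $\mathcal E_j$ be the event that
\[
\frac{|V_{j-1}\cap p_j(\Omega)|}{|\Omega|}<\frac{|V_{j-1}|}n-\delta\qquad\text{or}\qquad Z_j>\delta|\Omega| .
\]

\begin{lem}\label{lem:round}
For every $j$ we have $\Prob(\mathcal E_j)\le C_1\delta$.
\end{lem}

\begin{proof}
Let $h=\lceil60\log n\rceil\le\ell$, and write $p_j$ as in \eqref{eq:pj} using the last $h$ shuffle steps of the round. Condition on $\F_u$. This fixes $V=V_{j-1}$ and $\Lambda=\Lambda_{j-1}$, so $\mathcal E_j$ becomes a set of sequences $(t_1,\ldots,t_h)$. We first bound its measure under $\mu^{\otimes h}$.

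Under $\mu^{\otimes h}$, by \eqref{eq:mixing} with $r=1,2$, the point $p_j(\omega)$ takes each value with probability within $n^{-3}$ of $\frac1n$. For $\omega\ne\omega'$, the pair $(p_j(\omega),p_j(\omega'))$ takes each value in $[n]_2$ with probability within $n^{-3}$ of $\frac1{n(n-1)}$. Put $f=|V\cap p_j(\Omega)|/|\Omega|$ and $v=|V|/n$. Then $f$ has mean $v+O(n^{-2})$ and second moment at most $\frac1s+v^2+O(n^{-1})$. So $(f-v)^2$ has mean at most $2/s$. Also, there are at most $mn$ pairs $(y,\Lambda^k(y))$ with $1\le k<m$, so $Z_j$ has mean at most $3m|\Omega|^2/n$. By Markov's inequality and $n^{1/100}\le s\le n^{1/50}$,
\[
\mu^{\otimes h}(\mathcal E_j)\le\frac2{\delta^2s}+\frac{6ms}{\delta n}\le n^{-1/200}
\]
for large $n$, uniformly in the conditioning.

Now apply \eqref{eq:event} to the true conditional law of $(t_1,\ldots,t_h)$, take expectations, and use Lemma \ref{lem:cost}. For large $n$ this gives
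\[
\Prob(\mathcal E_j)\le\frac{200\,(h\delta+\log2)}{\log n}\le12001\,\delta .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:cycles}}

We have
\[
|V_{j-1}|-|V_j|=\epsilon_j|V_{j-1}\cap p_j(\Omega)|\ge|\Omega|\left(\frac{|V_{j-1}|}n-\delta-\one_{\mathcal E_j}-\one_{\{\epsilon_j=0\}}\right).
\]
By Lemma \ref{lem:round} and \eqref{eq:stationary},
\[
\E|V_j|\le\left(1-\frac{|\Omega|}n\right)\E|V_{j-1}|+(C_1+2)\delta|\Omega| .
\]
Since $K|\Omega|\ge mn$, iterating gives $\E|V_K|\le\left(e^{-m}+(C_1+2)\delta\right)n$.

Next, $Z_j\le|\Omega|$ always, so Lemma \ref{lem:round} gives $\E Z_j\le(C_1+1)\delta|\Omega|$. As $K|\Omega|\le3mn$, we get $\sum_j\E Z_j\le3(C_1+1)m\delta n$. Inserting these bounds in Lemma \ref{lem:count} and using $e^{-m}\le\frac1m$ proves the proposition. \qed

\section{The entropy of the ratios}\label{sec:entropy}

\subsection{Comparison with independent conjugates}

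Let $\mathcal I_i$ be the set of injections $\Omega_i\to[n]$, and let $Q$ be the uniform probability measure on $\mathcal I_1\times\cdots\times\mathcal I_m\times\{0,1\}$. The outcome of round $j$ is summarized by the point
\[
\xi_j\eqdf\left(p_j|_{\Omega_1},\ldots,p_j|_{\Omega_m},\epsilon_j\right)
\]
of this set.

\begin{lem}\label{lem:compare}
We have $\E\,D\big(\Law(\xi_1,\ldots,\xi_K\mid\F_0)\,\big\|\,Q^{\otimes K}\big)\le K(\ell\delta+3)$.
\end{lem}

\begin{proof}
Let $r=\sum_i|\Omega_i|\le2ms$. For large $n$ we have $r\le n^{1/25}$ and $(n)_r\ge\frac12n^r$. Moreover $e^{-\ell/20}\le n^{-r}$ by the choice of $\ell$.

Let $u$ be the time at which round $j$ starts, and use \eqref{eq:pj} with $h=\ell$. The $\Omega_i$ are disjoint, so \eqref{eq:mixing} applies to an $r$-tuple listing their union. It shows that under $\mu^{\otimes\ell}$, the tuple $(p_j|_{\Omega_i})_i$ takes each value with probability at most $2/(n)_r\le4n^{-r}$. This is at most $4$ times the uniform probability on $\prod_i\mathcal I_i$. So by Lemma \ref{lem:cost} and \eqref{eq:change}, the law of this tuple given $\F_u$ has expected relative entropy at most $\ell\delta+\log4$ with respect to the uniform measure. Appending the bit $\epsilon_j$ adds at most $\log2$. Hence
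\[
\E\,D\big(\Law(\xi_j\mid\F_u)\,\|\,Q\big)\le\ell\delta+3 .
\]
The variables $\xi_1,\ldots,\xi_{j-1}$ are $\F_u$-measurable. By convexity, the same bound therefore holds for $\Law(\xi_j\mid\F_0,\xi_1,\ldots,\xi_{j-1})$. Summing over $j$ with the chain rule gives the result.
\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}

Given $\F_0$, the tuple $L$ is a function of $(\xi_1,\ldots,\xi_K)$, and $L_i$ depends only on the $\mathcal I_i$-coordinates and the bits. The same formula defines a function on the whole space carrying $Q^{\otimes K}$. Let $R$ be the image of $Q^{\otimes K}$ under this function.

Under $Q^{\otimes K}$, and conditionally on the bits, $L_1,\ldots,L_m$ are independent and each has a law that is invariant under conjugation. A permutation commuting with $w\in S_n$ is determined by the image of one point from each cycle of $w$. So the conjugacy class of $w$ has at least $Nn^{-\cyc(w)}$ elements. It follows that
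\[
R(w_1,\ldots,w_m)\le\prod_{i=1}^m\frac{n^{\cyc(w_i)}}N .
\]
By Lemma \ref{lem:ratio}, the law of $L$ given $\F_0$ has Shannon entropy at most $\log|Y|$. Therefore
\[
\E\,D\big(\Law(L\mid\F_0)\,\|\,R\big)\ge-\log|Y|+m\log N-\log n\sum_{i=1}^m\E\,\cyc(L_i).
\]
Relative entropy does not increase under maps, so by Lemma \ref{lem:compare} the left hand side is at most
\[
K(\ell\delta+3)=(40m^2\delta+o(1))\,n\log n .
\]
Using Proposition \ref{prop:cycles} and $n\log n=(1+o(1))\log N$, we obtain
\[
\log|Y|\ge\left(m-2-(C_2+40)m^2\delta-o(1)\right)\log N .
\]
Here $m^2\delta=20c_0$. We now choose $c_0=\frac1{20(C_2+40)}$. Then $\log|Y|\ge(m-3-o(1))\log N$, which exceeds $(m-4)\log N$ for $n\ge n_0(m)$. \qed

\section{Proof of Theorems \ref{thm:gap} and \ref{thm:sets}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:sets}]
Let $m=\lceil5/\eta\rceil$, so $6\le m\le6/\eta$. Call a pair $(a,b)$ \emph{bad} if there is a nonempty $Y\subset S_n$ with
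\[
|Y|\le N^{1-\eta},\qquad|\partial_{a,b}Y|\le c_0m^{-3}|Y| .
\]
It suffices to show that a random pair is a.a.s. not bad.

For each $a$ satisfying the conclusion of Lemma \ref{lem:cycles}, fix $s$ and $m$ cycles $c_1,\ldots,c_m$ of $a$ with lengths in $[s,2s)$. We view each $c_i$ as an element of $S_n$. Any $z\in\langle c_i\rangle$ of order at least $m$ commutes with $a$ and has the same support as $c_i$. All its cycles in that support have length at least $m$.

Given such an $a$, call $b$ \emph{$i$-isolated} if $(a,b)$ is bad, but $(a,bz)$ is not bad for any $z\in\langle c_i\rangle$ of order at least $m$. Two $i$-isolated points in the same left coset of $\langle c_i\rangle$ differ by an element of order less than $m$. A cyclic group has at most $m^2$ such elements, and each coset has at least $s$ points. Hence, conditionally on $a$, the probability that $b$ is $i$-isolated for some $i$ is at most $m^3/s=o(1)$.

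Together with Lemmas \ref{lem:mixing} and \ref{lem:cycles}, this shows that a.a.s. $(a,b)$ is mixing, the cycles $c_i$ exist, and $b$ is not $i$-isolated for any $i$. Suppose that such a pair is bad. Then there is a system of $m$ twists $z_i\in\langle c_i\rangle$ for which every $(a,bz_i)$ is also bad. The corresponding sets $Y_0,\ldots,Y_m$ satisfy the hypotheses of Proposition \ref{prop:main}, but
\[
|Y_0|\cdots|Y_m|\le N^{(m+1)(1-\eta)}\le N^{m-4}.
\]
This is a contradiction for $n\ge n_0(m)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
We work on the event of Theorem \ref{thm:sets} with $\eta/3$ in place of $\eta$. Thus, with $M=N^{1-\eta/3}$ and $\epsilon=c(\eta/3)^3$, every set $Y$ with $|Y|\le M$ has $|\partial_{a,b}Y|\ge\epsilon|Y|$. Let $T$ act on $\ell^2(S_n)$, with counting measure, by $Tf(x)=\frac14\sum_tf(xt)$, where $t$ runs over the list $a,a^{-1},b,b^{-1}$. Put $\theta=\epsilon^2/32$.

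We first recall Cheeger's argument. Let $f\ge0$ be supported on at most $M$ points. Applying the isoperimetric inequality to the level sets of $f^2$, and then Cauchy--Schwarz, gives
\[
2\epsilon\|f\|^2\le\sum_{x,t}|f(x)^2-f(xt)^2|\le\big(8\langle(1-T)f,f\rangle\big)^{1/2}\big(16\|f\|^2\big)^{1/2}.
\]
So $\langle Tf,f\rangle\le(1-\theta)\|f\|^2$. Since $T$ is symmetric with nonnegative entries, it follows that
\[
\|\one_YT\one_Y\|\le1-\theta\qquad\text{whenever }|Y|\le M .
\]

Now let $f$ be any probability vector and let $Y=\{f>2/M\}\cup\{Tf>2/M\}$. Then $|Y|\le M$, and the restrictions of $f$ and of $Tf$ to the complement of $Y$ both have norm at most $\sqrt{2/M}$. Hence
\[
\|Tf\|\le(1-\theta)\|f\|+3M^{-1/2}.
\]
Iterate this $k=\lceil\frac{\log N}{2\theta}\rceil$ times, starting from the point mass $f_0$ at the identity. We get
\begin{equation}\label{eq:flat}
\|T^kf_0\|\le N^{-1/2}+3\theta^{-1}M^{-1/2}\le4\theta^{-1}M^{-1/2}.
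\end{equation}
Each irreducible $\pi$ occurs $\dim\pi$ times in $\ell^2(S_n)$, so
\[
(\dim\pi)\,\|\pi(T)\|^{2k}\le\Tr\,T^{2k}=N\|T^kf_0\|^2\le16\,\theta^{-2}N^{\eta/3}.
\]
If $\dim\pi\ge N^\eta$ and $n$ is large, this gives $\|\pi(T)\|^{2k}\le N^{-\eta/2}$. As $k\le\theta^{-1}\log N$, we conclude that $\|\pi(T)\|\le e^{-\eta\theta/4}$. Finally, $\eta\theta$ is an absolute constant times $\eta^7$.
\end{proof}

\section{Proof of Theorem \ref{thm:surfaces} about random covers}\label{sec:surfaces}

Let $g\ge2$ be the genus of $X$, and write $\Pi=\langle\alpha_1,\beta_1,\ldots,\alpha_g,\beta_g\mid\prod_i[\alpha_i,\beta_i]\rangle$.

\begin{lem}\label{lem:handle}
The law of $(\psi(\alpha_1),\psi(\beta_1))$ is within $o(1)$ in total variation of the uniform measure on $S_n^2$.
\end{lem}

\begin{proof}
Let $\zeta(u)=\sum_\chi\chi(1)^{-u}$, the sum being over the irreducible characters of $S_n$. Liebeck and Shalev \cite{LS} proved that $\zeta(u)\to2$ as $n\to\infty$ for each fixed $u>0$. By Frobenius' formula, the number of $2h$-tuples whose product of $h$ commutators equals $x$ is $N^{2h-1}\sum_\chi\chi(x)\chi(1)^{1-2h}$. So the density of our law with respect to the uniform measure is
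\[
(a,b)\mapsto\frac1{\zeta(2g-2)}\sum_\chi\chi([a,b])\,\chi(1)^{3-2g}.
\]
The two linear characters contribute $2/\zeta(2g-2)\to1$. For uniform $(a,b)$, the commutator has density $\sum_\chi\chi/\chi(1)$ on $S_n$, whose $L^2$ norm is $\zeta(2)^{1/2}$. So $\E|\chi([a,b])|\le\zeta(2)^{1/2}$ by Cauchy--Schwarz. The remaining characters therefore contribute at most $\zeta(2)^{1/2}(\zeta(1)-2)=o(1)$ in $L^1$.
\end{proof}

Put $a=\psi(\alpha_1)$ and $b=\psi(\beta_1)$. By Lemma \ref{lem:handle} and Theorem \ref{thm:gap}, a.a.s.
\begin{equation}\label{eq:handle-gap}
\|\pi(T)\|\le1-c(\eta/3)^7\qquad\text{whenever }\dim\pi\ge N^{\eta/3}.
\end{equation}
Let $\lambda>0$. For an irreducible representation $(\pi,W)$, let $E_\pi$ be the span of the Laplace eigenfunctions $f:\mathbb H\to W$ with eigenvalue at most $\lambda$ that satisfy $f(wz)=\pi(\psi(w))f(z)$ for all $w\in\Pi$. Decomposing the regular representation shows that $\widehat X_n$ has exactly $\sum_\pi\dim\pi\cdot\dim E_\pi$ eigenvalues in $[0,\lambda]$.

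Let $\mathcal D$ be a compact fundamental polygon, of area $|\mathcal D|$. For $f\in E_\pi$ let $v\in W$ be the mean of $f$ over $\mathcal D$. The means over $\alpha_1\mathcal D$ and $\beta_1\mathcal D$ are $\pi(a)v$ and $\pi(b)v$. Apply the Poincar\'e inequality on a fixed disc containing these three polygons. This disc is covered by boundedly many translates of $\mathcal D$, so for a constant $C_X$ depending only on $X$,
\[
\int_{\mathcal D}\|f-v\|^2+\|\pi(a)v-v\|^2+\|\pi(b)v-v\|^2\le C_X\int_{\mathcal D}\|\nabla f\|^2\le C_X\lambda\int_{\mathcal D}\|f\|^2 .
\]
If $C_X\lambda\le\frac12$, this implies $\int_{\mathcal D}\|f\|^2\le2|\mathcal D|\,\|v\|^2$. Hence $f\mapsto v$ is injective and $\dim E_\pi\le\dim\pi$. It also gives
\[
\langle(1-\pi(T))v,v\rangle=\tfrac14\left(\|\pi(a)v-v\|^2+\|\pi(b)v-v\|^2\right)\le\tfrac12C_X|\mathcal D|\,\lambda\,\|v\|^2 .
\]
Take $\lambda=c_X\eta^7$ with $c_X$ small enough in terms of $X$. Then \eqref{eq:handle-gap} forces $E_\pi=0$ when $\dim\pi\ge N^{\eta/3}$. So for large $n$ the number of eigenvalues in $[0,\lambda]$ is at most
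\[
\sum_{\dim\pi<N^{\eta/3}}(\dim\pi)^2\le2^nN^{2\eta/3}\le N^\eta .
\]
This proves Theorem \ref{thm:surfaces}. \qed

\end{document}
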